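\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary*}{Corollary}
\newtheorem{question}{Question}

\newcommand{\Sn}{\mathfrak S_n}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\bk}{\mathbf k}

\title[Kronecker zeros]
{The probability that a Kronecker coefficient is zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the Kronecker coefficient of three uniformly random
irreducible characters of $\Sn$ is nonzero with probability $\to1$ as
$n\to\infty$, and we find its asymptotic size. More generally, a product of
three irreducible characters contains every irreducible character once
their largest hook lengths have product at most $cn^2$, which is best
possible apart from the constant $c$. Along the way we prove the character
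bound conjectured by Moore and Russell.
\end{abstract}
\maketitle

\section{Introduction}
Pick three irreducible characters $\chi^\lambda,\chi^\mu,\chi^\nu$ of the
symmetric group $\Sn$, independently and uniformly at random. By a theorem
of Miller~\cite{M}, it is very likely that almost all terms of the sum
\[
g(\lambda,\mu,\nu)=\frac1{n!}\sum_{\sigma\in\Sn}
\chi^\lambda(\sigma)\chi^\mu(\sigma)\chi^\nu(\sigma)
\]
are zero. How likely is it that the sum itself, the Kronecker coefficient,
is zero? We show that the asymptotic answer is zero, as conjectured by Pak,
Panova and Vallejo~\cite{PPV}. Write $f^\lambda=\chi^\lambda(1)$.

\begin{theorem}\label{T:random}
For an absolute constant $c'>0$, the product of three random irreducible
characters of $\Sn$ contains every irreducible character with probability
$1-O(\exp(-c'n^{1/6}))$. In particular $g(\lambda,\mu,\nu)\ne0$ with
probability $\to1$. Moreover, as $n\to\infty$,
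\[
\frac{n!\,g(\lambda,\mu,\nu)}{f^\lambda f^\mu f^\nu}\to e^{6561/1000}
\quad\text{in probability.}
\]
\end{theorem}

The reason is a criterion with no randomness in it. Let
$h_\lambda=\lambda_1+\lambda_1'-1$ be the largest hook length of $\lambda$,
where $\lambda'$ is the conjugate partition.

\begin{theorem}\label{T:main}
There is an absolute constant $c>0$ with the following property. If
$\lambda,\mu,\nu$ are partitions of $n$ and
$\epsilon=h_\lambda h_\mu h_\nu/n^2$ is at most $c$, then for every
partition $\kappa$ of $n$,
\[
\langle\chi^\lambda\chi^\mu\chi^\nu,\chi^\kappa\rangle
=\frac{f^\lambda f^\mu f^\nu f^\kappa}{n!}\,e^{O(\epsilon n)}>0,
\]
with an absolute implied constant. In particular $g(\lambda,\mu,\nu)>0$.
\end{theorem}

So no Kronecker coefficient vanishes when the three diagrams have
$o(n^{2/3})$ rows and columns and $n$ is large. The exponent $2/3$ cannot
be raised. For diagrams of bounded proportions we obtain the order of
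growth conjectured in special cases in~\cite{PP,PPY}.

\begin{corollary*}
Fix $A$. If $\lambda,\mu,\nu$ have at most $A\sqrt n$ rows and columns and
$n$ is large, then $g(\lambda,\mu,\nu)=\sqrt{n!}\,e^{O(n)}$. The ratio
$n!\,g(\lambda,\lambda,\lambda)/(f^\lambda)^3$ tends to $e^{-1/24}$ along
the staircases and to $e^{-1/3}$ along the squares.
\end{corollary*}

One ingredient is a bound on individual character values. Put
$\hat\chi^\lambda=\chi^\lambda/f^\lambda$, and let $|\sigma|$ be the least
number of transpositions with product $\sigma$.

\begin{theorem}\label{T:bound}
For every partition $\lambda$ of $n$ and every $\sigma\in\Sn$,
\[
|\hat\chi^\lambda(\sigma)|\le(120\,h_\lambda/n)^{|\sigma|}.
\]
\end{theorem}

Moore and Russell~\cite{MR} conjectured such a bound for
$h_\lambda=O(\sqrt n)$. F\'eray and \'Sniady~\cite{FS} proved one with
$\max(h_\lambda,|\sigma|)$ in place of $h_\lambda$. The closest earlier
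results on products are those of Sellke~\cite{Se}, who showed that some
bounded number of random factors suffices in Theorem~\ref{T:random}, and of
Luo and Sellke~\cite{LS}, who showed that the square of the staircase
character contains almost all irreducible characters. A recent
preprint~\cite{O} gives, for each $n\ne2,4,9$, an irreducible character
whose square contains all of them.

Section~\ref{S:proofs} contains the proofs. Section~\ref{S:remarks}
discusses sharpness and what is left open.

\section{Proofs}\label{S:proofs}
We first write character values as averages of products of bounded
operators, which gives Theorem~\ref{T:bound}. The same formula then shows
that the different cycles of a permutation contribute almost independently,
and this lets us take the logarithm of the sum in Theorem~\ref{T:main}.

A \emph{type} is a list $\bk=(k_1,\ldots,k_r)$ of integers $k_a\ge2$. We
always write $r$ for its length and $s$ for its sum, so that $r\le s/2$. A
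permutation $\sigma$ has type $\bk$ if these are the lengths of its
nontrivial cycles, and then $|\sigma|=s-r$. Put $(n)_s=n!/(n-s)!$.

\subsection{}
Fix a partition $\lambda$ of $n$ and a type $\bk$ with $s\le n$, and put
$h=h_\lambda$. Consider the real exterior algebra on generators
$x^a_z,y^a_z$, where $1\le a\le r$ and $z$ runs over the boxes of
$\lambda$. Suppose that each box $z$ carries a symmetric $r\times r$ matrix
$w^z$ with ones on the diagonal. For $P$ in the algebra, let $E_w(P)$ be
the constant term of
\[
\exp\Big(\sum_{z,a,b}w^z_{ab}\,
\frac{\partial}{\partial y^b_z}\frac{\partial}{\partial x^a_z}\Big)P .
\]
Equivalently, $E_w$ is given by Wick's rule: it vanishes on monomials with
unequal numbers of $x$'s and $y$'s, and
\[
E_w(x^a_zy^b_{z'})=\delta_{zz'}w^z_{ab},\qquad
E_w(x_1y_1\cdots x_my_m)=\det\big(E_w(x_uy_v)\big)_{u,v}
\]
for any generators $x_u$ of the first kind and $y_v$ of the second.

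Let $X^a$ be the $\lambda_1'\times\lambda_1$ matrix with $x^a_{(i,j)}$ in
position $(i,j)$, and let $Y^a$ be the $\lambda_1\times\lambda_1'$ matrix
with $y^a_{(i,j)}$ in position $(j,i)$, the entries being zero when
$(i,j)\notin\lambda$. Put
\[
P_\bk=\prod_{a=1}^r\tr\big((X^aY^a)^{k_a}\big).
\]

\begin{lemma}\label{L:wick}
If all $w^z_{ab}$ equal $1$ and $\sigma$ has type $\bk$, then
$E_w(P_\bk)=(n)_s\,\hat\chi^\lambda(\sigma)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:wick}]
Take $\sigma\in\mathfrak S_s$. Stanley's character formula, in the form
proved by F\'eray and \'Sniady~\cite{FS}, says that
\[
(n)_s\,\hat\chi^\lambda(\sigma)=\sum_{\rho\in\mathfrak S_s}\sgn(\rho)N(\rho).
\]
Here $N(\rho)$ counts the maps $u\mapsto(i_u,j_u)$ from $\{1,\ldots,s\}$ to
the boxes of $\lambda$, not necessarily injective, such that $j$ is
constant on the cycles of $\rho$ and $i$ is constant on the cycles of
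$\sigma\rho^{-1}$. Omitting superscripts, we have
\[
P_\bk=\sum_{i,j}\prod_{u=1}^s x_{(i_u,j_u)}\,y_{(i_{\sigma u},j_u)}.
\]
The term of Wick's determinant indexed by $\rho$ is $\sgn(\rho)$ if
$(i_{\sigma u},j_u)=(i_{\rho u},j_{\rho u})$ for all $u$, and zero
otherwise. This is the condition that defines $N(\rho)$.
\end{proof}

For a vector $v$ in a finite-dimensional Euclidean space, let $L(v)$ be
left multiplication by $v$ on the exterior algebra of that space. These
operators anticommute, and $L(v)^*L(v')+L(v')L(v)^*=\langle v,v'\rangle$.
All norms below are operator norms, with a matrix of operators acting on
columns of vectors.

\begin{lemma}\label{L:norm}
Let $v_{ij}$ be orthonormal vectors indexed by some of the positions in a
$p\times p'$ rectangle, and let $v_{ij}=0$ at the other positions. Then the
$p\times p'$ matrices $(L(v_{ij})^*)$ and $(L(v_{ij}))$ have norm at most
$\sqrt{p+p'-1}$.
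\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:norm}]
The second matrix is the adjoint of a $p'\times p$ matrix of the first
kind, so it is enough to treat $R=(L(v_{ij})^*)$. We may assume that no
$v_{ij}$ is zero. Indeed, if we fill the other positions with new
orthonormal vectors perpendicular to the given space, then the old matrix
is a compression of the new one. Now
\[
RR^*=p'-\sum_{i,l}e_{il}\otimes G_{li},\qquad
G_{li}=\sum_jL(v_{lj})L(v_{ij})^*,
\]
where the $e_{il}$ are matrix units. The $G_{li}$ give the action of
$\mathfrak{gl}_p$ on the exterior algebra of the sum of
$\mathbb R^p\otimes\mathbb R^{p'}$ and a trivial module. This
representation is polynomial, so it embeds in a direct sum of tensor powers
$(\mathbb R^p)^{\otimes m}$. On
$\mathbb R^p\otimes(\mathbb R^p)^{\otimes m}$ the operator
$\sum e_{il}\otimes G_{li}$ is the sum of the transpositions of the first
factor with the others, which is a Jucys--Murphy element. By Schur--Weyl
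duality its eigenvalues are contents $j-i$ of boxes $(i,j)$ with $i\le p$.
They are therefore at least $1-p$, and $\|RR^*\|\le p'+p-1$.
\end{proof}

Now suppose that every $w^z$ is positive semidefinite. We realize $E_w$ by
the construction of Osterwalder and Schrader~\cite{OS}. Choose vectors
$u^a_z$ in a Euclidean space $U$ with
$\langle u^a_z,u^b_{z'}\rangle=\delta_{zz'}w^z_{ab}$, and let the
generators act on the exterior algebra of $U\oplus U$ by
\[
x^a_z=L(u^a_z,0)^*+L(0,u^a_z),\qquad y^a_z=L(u^a_z,0)-L(0,u^a_z)^*.
\]
All of these operators anticommute, so we have a representation. The
functional $P\mapsto\langle P1,1\rangle$ agrees with $E_w$ on products of
two generators, and hence everywhere by Wick's theorem. Thus
\begin{equation}\label{E:state}
|E_w(P)|\le\|P\|.
\end{equation}
For fixed $a$ the vectors $u^a_z$ are orthonormal. So Lemma~\ref{L:norm}
shows that if $R$ is a $p\times p'$ submatrix of $X^a$ or $Y^a$, possibly
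with some entries replaced by zero, then
\begin{equation}\label{E:sub}
\|R\|\le2\sqrt{p+p'-1}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:bound}]
Take all $w^z_{ab}=1$, and write $X=X^a$ and $Y=Y^a$. By~\eqref{E:sub}
these matrices have norm at most $2\sqrt h$, while row $i$ of $X$ and
column $i$ of $Y$ have norm at most $2\sqrt{\lambda_i}$. Hence
\[
\big\|\tr\big(X(YX)^{k-1}Y\big)\big\|\le\sum_i4\lambda_i(4h)^{k-1}
=4n(4h)^{k-1}.
\]
By Lemma~\ref{L:wick} and~\eqref{E:state},
$(n)_s|\hat\chi^\lambda(\sigma)|\le4^sn^rh^{s-r}$. Since $(n)_s\ge(n/e)^s$,
we get $|\hat\chi^\lambda(\sigma)|\le(4e)^s(h/n)^{|\sigma|}$. Finally
$s\le2|\sigma|$ and $16e^2<120$.
\end{proof}

\subsection{}
Let $m$ be a function on the types with $s\le n$ that does not depend on
the order of the entries, with $m(\emptyset)=1$. Its \emph{cumulant}
$m^\circ$ is defined on nonempty types by
\[
m(\bk)=\sum_\Pi\prod_{I\in\Pi}m^\circ(\bk_I),
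\]
where $\Pi$ runs over the set partitions of $\{1,\ldots,r\}$ and $\bk_I$ is
the sublist indexed by $I$. With $T$ running over the trees on
$\{1,\ldots,r\}$, put
\begin{equation}\label{E:cayley}
\tau(\bk)=\sum_T\prod_{ab\in T}\frac{k_ak_b}{n}
=n^{1-r}k_1\cdots k_r\,s^{r-2},
\end{equation}
the second equality being Cayley's formula. Call $m$ \emph{$A$-tame} if
\[
|m^\circ(\bk)|\le A^s\tau(\bk)\qquad\text{whenever }0<s\le n/2.
\]
For $\sigma$ of type $\bk$, define
\[
m_\lambda(\bk)=\frac{(n)_s\,\hat\chi^\lambda(\sigma)}{n^r\,h_\lambda^{s-r}}.
\]

The next lemma is the main step. For fixed $\bk$ it is a form of the
approximate factorization of characters studied by Biane~\cite{B} and
\'Sniady~\cite{Sn}; what we need is uniformity in $\bk$. The method of
proof, a tree expansion organized by scales and estimated in norm, comes
from constructive field theory~\cite{AR,GK,R}.

\begin{lemma}\label{L:key}
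For every partition $\lambda$ of $n$, the function $m_\lambda$ is
$2^{26}$-tame.
\end{lemma}

We use the forest formula of Brydges and Kennedy~\cite{BK} in the iterated
form given by Abdesselam and Rivasseau~\cite[\S IV]{AR}. Let $\Phi$ be a
polynomial in the off-diagonal entries of symmetric $r\times r$ matrices
$w^1,\ldots,w^Q$. Then its value when all entries are $1$ is
\begin{equation}\label{E:forest}
\sum_F\ \sum_{\ell:F\to\{1,\ldots,Q\}}\ \int_{[0,1]^F}
\Big(\prod_{ab\in F}\frac{\partial}{\partial w_{ab}^{\ell(ab)}}\Big)
\Phi\,\Big|_{w=w(t)}\,dt .
\end{equation}
Here $F$ runs over the edge sets of forests on $\{1,\ldots,r\}$, and
$\ell(e)$ is called the level of the edge $e$. The entry $w^q_{ab}(t)$ is
zero unless $a$ and $b$ are joined in $F$ by a path of edges of level at
most $q$. In that case it is the least $t_e$ among the edges of level
exactly $q$ on the path, or $1$ if there are none.

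Each $w^q(t)$ is positive semidefinite. Indeed, it is the average over
$0<\theta<1$ of the $0$--$1$ matrix of an equivalence relation, namely
connection by edges $e$ with $\ell(e)<q$, or with $\ell(e)=q$ and
$t_e>\theta$.

\begin{proof}[Proof of Lemma~\ref{L:key}]
\emph{Step 1: levels of boxes.}
Give row $i$ and column $j$ of $\lambda$ the labels
\[
\alpha_i=\lambda_i-i+\lambda_1',\qquad \beta_j=j-1-\lambda_j'+\lambda_1'.
\]
These are distinct integers between $0$ and $h$, and $(i,j)\in\lambda$ if
and only if $\alpha_i>\beta_j$. Let $B=64^2$, choose $Q$ with
$B^{Q-1}\le h<B^Q$, and write the labels in base $B$ with $Q$ digits. The
\emph{level} of a box $(i,j)$ is the first position, counted from the left,
in which $\alpha_i$ and $\beta_j$ differ. Let $n_q$ be the number of boxes
of level $q$, so that $\sum n_q=n$. For a matrix $W$ of operators with the
shape of $X^a$ or of $Y^a$, let $M_q(W)$ be the matrix obtained by keeping
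only the entries that belong to boxes of level $q$.

Group the rows and columns by their first $q-1$ digits. A group has at most
$B^{Q-q+1}\le B^{2-q}h$ members, and $M_q(W)$ is block diagonal with
respect to the groups. If we also fix the $q$th digit of $\alpha_i$, then
the boxes of level $q$ form a single rectangle in each group, and
restricting to these rectangles does not increase the norm. Together
with~\eqref{E:sub}, this gives
\begin{equation}\label{E:mask}
\|M_q(W)\|\le B\|W\|,\qquad
\|M_q(X^a)\|,\ \|M_q(Y^a)\|\le2B\sqrt h\cdot64^{-q}.
\end{equation}
Treating one row at a time as in the proof of Theorem~\ref{T:bound}, and
applying the Cauchy--Schwarz inequality, we also have for any
$\lambda_1\times\lambda_1$ matrix $W$ of operators
\begin{equation}\label{E:trace}
\big\|\tr\big(M_p(X^a)\,W\,M_{p'}(Y^a)\big)\big\|
\le4\sqrt{n_pn_{p'}}\,\|W\|.
\end{equation}

\emph{Step 2: the expansion.}
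Let all boxes of level $q$ carry the same matrix $w^q$, and
apply~\eqref{E:forest} to $\Phi=E_w(P_\bk)$. Differentiating with respect
to $w^q_{ab}$ amounts to applying
\[
\Delta^q_{ab}=\sum_{z\text{ of level }q}\Big(
\frac{\partial}{\partial y^b_z}\frac{\partial}{\partial x^a_z}
+\frac{\partial}{\partial y^a_z}\frac{\partial}{\partial x^b_z}\Big)
\]
inside $E_w$. The matrices $w^q(t)$ vanish between different components of
$F$, so each term of~\eqref{E:forest} is a product over the components. By
Lemma~\ref{L:wick}, the cumulant is therefore the sum over trees:
\begin{equation}\label{E:trees}
n^rh^{s-r}m_\lambda^\circ(\bk)=\sum_T\sum_\ell\int_{[0,1]^T}
E_{w(t)}\Big(\prod_{ab\in T}\Delta^{\ell(ab)}_{ab}\,P_\bk\Big)\,dt .
\end{equation}

Fix $T$, and view the $a$th factor of $P_\bk$ as a cyclic word in $2k_a$
letters, alternately $X^a$ and $Y^a$. By Leibniz's rule, $\Delta^q_{ab}$
deletes one letter from word $a$ and one letter of the opposite kind from
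word $b$, sets their two boxes equal, and sums over the boxes of level $q$.
There are at most $\prod_{ab\in T}2k_ak_b$ ways to choose the deleted
letters. Fix one of them.

Enlarge $T$ to a tree $D$ by joining $a$ to a new leaf for each undeleted
letter of word $a$. Call the new edges \emph{outer} and the old ones
\emph{inner}. Expand each undeleted letter as $X^a=\sum_qM_q(X^a)$ or
$Y^a=\sum_qM_q(Y^a)$. We are then summing over assignments $\ell$ of levels
to all edges of $D$.

Root $T$ at a vertex of degree at most one. Its word has at least three
consecutive undeleted letters, so we can rotate it to begin with an
undeleted $X$ and end with an undeleted $Y$. Call these two outer edges
\emph{special}, and the other $2(s-r)$ outer edges \emph{ordinary}.

\emph{Step 3: the size of one term.}
Suppose that $b$ is a child of $a$, and that their edge has level $q$ and
deletes an $X^a$ and a $Y^b$. Cutting word $b$ open at the deleted letter
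leaves a linear word $W=X^bY^b\cdots X^b$. The sum over the common box
replaces the deleted $X^a$ by $M_q(W)$. The same holds with $X$ and $Y$
exchanged. Make these substitutions from the leaves of $T$ to the root.
Deleting and reordering generators introduces a sign, but this sign depends
only on the positions of the letters and not on the matrix indices. So, up
to sign, we obtain a single trace. It contains each undeleted letter once,
and one further operation $M_q$ for each of the $r-1$ inner edges.
By~\eqref{E:state}, \eqref{E:mask} and~\eqref{E:trace}, the term belonging
to $\ell$ is at most
\begin{equation}\label{E:term}
4B^{r-1}(4B^2h)^{s-r}\,\omega(\ell),\qquad
\omega(\ell)=\sqrt{n_pn_{p'}}\prod_{e\text{ ordinary}}64^{-\ell(e)},
\end{equation}
in absolute value, where $p,p'$ are the levels of the special edges.

\emph{Step 4: most terms vanish.}
Form $D_q$ from $D$ by contracting the inner edges of level less than $q$
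and removing the outer edges of level less than $q$ with their leaves. A
vertex of $D_q$ that comes from a set $K$ of vertices of $T$ will be called
a \emph{cluster}. Call $\ell$ \emph{admissible} if, for every $q$, no
cluster of $D_q$ has degree one, and the two edges at any cluster of degree
two have the same level. We claim that the other assignments contribute
nothing.

Consider a monomial of $P_\bk$ that makes a nonzero contribution, and a
cluster $K$ of $D_q$. The variables coming from the words in $K$ are
\emph{balanced}: each row index occurs equally often among the $x$'s and
the $y$'s, and so does each column index. Each contracted edge deletes an
$x$ and a $y$ with the same box. The undeleted variables of level less than
$q$ also split into such pairs within $K$, by Wick's rule, because
$w^{q'}_{ab}(t)=0$ when $q'<q$, $a\in K$ and $b\notin K$. So the remaining
variables, one for each edge of $D_q$ at $K$, are balanced as well. There
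cannot be exactly one of them. If there are exactly two, they have the same
box and hence the same level. This proves the claim.

\emph{Step 5: the sum over levels.}
We show that
\begin{equation}\label{E:kraft}
\sum_{\ell\text{ admissible}}\omega(\ell)\le n.
\end{equation}
Reveal an admissible $\ell$ in stages, naming at stage $q$ the set of edges
of level $q$. Before stage $q$ we know $D_q$. Let $o_q$ be its number of
ordinary edges. Then $D_q$ has at most $o_q+2$ leaves, so its edges fall
into at most $2(o_q+2)$ maximal paths whose interior vertices have degree
two. The level is constant on each such path. So if $o_q\ge1$, there are at
most $4^{o_q+2}\le64^{o_q}$ possibilities at stage $q$.

Stop before the first stage $q$ with $o_q=0$. The history so far determines
\[
\prod_{e\text{ ordinary}}64^{-\ell(e)}=\prod_{q'<q}64^{-o_{q'}}.
\]
This number is at most the probability of the history when each stage is
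chosen uniformly among its possibilities, so its sum over all histories is
at most $1$. When we stop, either $D_q$ has no edges, or it is a path
between the two special leaves. In the first case $\ell$ is determined and
$\sqrt{n_pn_{p'}}\le n$. In the second case the remaining edges have a
common level $p=p'$, and $\sum_pn_p\le n$. This proves~\eqref{E:kraft}.

Combining~\eqref{E:trees}, \eqref{E:term} and~\eqref{E:kraft} gives
\[
|m_\lambda^\circ(\bk)|\le4(2B)^{r-1}(4B^2)^{s-r}\tau(\bk)
\le(4B^2)^s\tau(\bk),
\]
and $4B^2=2^{26}$.
\end{proof}

Two more facts about tame functions are needed.

\begin{lemma}\label{L:product}
If $m_1$ is $A_1$-tame and $m_2$ is $A_2$-tame, then $m_1m_2$ is
$3A_1A_2$-tame.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:product}]
The cumulant of $m_1m_2$ at $\bk$ is the sum of
$\prod_{I\in\Pi_1}m_1^\circ(\bk_I)\prod_{I\in\Pi_2}m_2^\circ(\bk_I)$ over
the pairs of set partitions whose join has one block. Give the edge $ab$
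the weight $k_ak_b/n$, and give a set of edges the product of their
weights. By tameness, the cumulant is at most $(A_1A_2)^s$ times the total
weight of the pairs of forests $F_1,F_2$ with connected union. Such a pair
is specified by a spanning tree of the union, an assignment of each of its
edges to one of the two forests, and the sets of remaining edges of $F_1$
and of $F_2$. For $s\le n/2$ the total weight is therefore at most
\[
2^{r-1}\tau(\bk)\prod_{a<b}\Big(1+\frac{k_ak_b}n\Big)^2
\le2^{s/2}e^{s^2/n}\tau(\bk)\le3^s\tau(\bk).\qedhere
\]
\end{proof}

\begin{lemma}\label{L:falling}
The function $d(\bk)=n^s/(n)_s$ is $64$-tame.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:falling}]
Let $s\le n/2$. If $r=1$, then $d^\circ(\bk)=d(\bk)\le2^s$ and
$\tau(\bk)=1$, so assume that $r\ge2$. Give a word of length $j$ the weight
$n^{-j}$. Then $d(\bk)=\prod_{u=1}^s(1-\frac{u-1}n)^{-1}$ is the total
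weight of the families of words $W_1,\ldots,W_s$ in which $W_u$ uses only
the letters $1,\ldots,u-1$. Divide $\{1,\ldots,s\}$ into blocks of sizes
$k_1,\ldots,k_r$, and link two blocks if a point of one occurs in the word
of a point of the other. Decomposing into components shows that
$d^\circ(\bk)$ is the total weight of the connected families.

For a connected family we can choose a tree $T$ on the blocks, and for each
of its edges a pair of points that links the two blocks. Say that $u$ lies
in $j_u$ of these pairs. The words containing $j$ prescribed distinct
letters have total weight at most $j!\,n^{-j}2^{j+1}$, as one sees by
ordering those letters and filling the $j+1$ gaps freely. So the families
compatible with our choices have total weight at most
$2^{s+r}n^{1-r}\prod_uj_u!$.

If block $a$ has degree $D_a$ in $T$, then summing $\prod j_u!$ over the
choices of points in this block gives
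\[
k_a(k_a+1)\cdots(k_a+D_a-1)\le(D_a-1)!\,2^{k_a+2D_a}.
\]
We have $\sum D_a=2r-2$. There are at most $4^r$ degree sequences, each
belonging to $(r-2)!/\prod(D_a-1)!$ trees. Hence
\[
0\le d^\circ(\bk)\le2^{2s+7r}(r-2)!\,n^{1-r}\le64^s\tau(\bk).\qedhere
\]
\end{proof}

\subsection{}
We can now take the logarithm.

\begin{proof}[Proof of Theorem~\ref{T:main}]
The multiplicity in question is
$f^\lambda f^\mu f^\nu f^\kappa Z(1)/n!$, where
\[
Z(t)=\sum_{\sigma\in\Sn}t^{|\sigma|}\,
\hat\chi^\lambda(\sigma)\hat\chi^\mu(\sigma)
\hat\chi^\nu(\sigma)\hat\chi^\kappa(\sigma)=\sum_{v\ge0}a_vt^v .
\]
Write $\log Z(t)=\sum_{v\ge1}b_vt^v$ as a formal power series, and put
$N=\lfloor n/4\rfloor$. We first show that
\begin{equation}\label{E:coeff}
|b_v|\le n\eta^v\quad(v\le N),\qquad |a_v|\le\eta^v\quad(v>N),
\end{equation}
where $\eta=C\epsilon$ and $C\ge1$ is an absolute constant.

By Lemmas~\ref{L:key}, \ref{L:product} and~\ref{L:falling}, the function
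$m=m_\lambda m_\mu m_\nu m_\kappa d^3$ is $A$-tame for an absolute constant
$A$. There are $(n)_s/(k_1\cdots k_r)$ ordered lists of disjoint cycles
with lengths $k_1,\ldots,k_r$. So with
$\epsilon_0=\epsilon h_\kappa/n\le\epsilon$ we have
\[
Z(t)=\sum_{\bk:\ s\le n}
\frac{n^r(\epsilon_0t)^{s-r}}{r!\,k_1\cdots k_r}\,m(\bk).
\]
Let $1\le v\le N$. There are $2^{v-1}$ types with $s-r=v$, and each has
$s\le2v\le n/2$. The exponential formula and~\eqref{E:cayley} give
\[
|b_v|=\Big|\sum_{\bk:\ s-r=v}
\frac{n^r\epsilon_0^v\,m^\circ(\bk)}{r!\,k_1\cdots k_r}\Big|
\le n\epsilon^v\sum_{\bk:\ s-r=v}\frac{A^ss^{r-2}}{r!}
\le n(2e^2A^2\epsilon)^v .
\]
Next, the number of permutations with $|\sigma|=v$ is the $v$th elementary
symmetric function of $1,\ldots,n-1$, so it is at most $(n^2/2)^v/v!$. For
$v>n/4$, Theorem~\ref{T:bound} therefore gives
\[
|a_v|\le\frac{(n^2/2)^v}{v!}\Big(\frac{120^4\epsilon}{n}\Big)^v
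\le(2e\cdot120^4\epsilon)^v .
\]
This proves~\eqref{E:coeff}.

Take $c=10^{-3}/C$, so that $\eta\le10^{-3}$. A partition of $n$ has
largest hook length at least $\sqrt n$, so $\epsilon\ge n^{-1/2}$ and
certainly $N\ge2$. Put $G(t)=\sum_{v\le N}b_vt^v$. On the circle
$|t|=1/(2\eta)$ we have $|G(t)|\le n$. By Cauchy's inequality, the
coefficient of $t^v$ in $e^{G(t)}$ is at most $e^n(2\eta)^v\le(110\eta)^v$
in absolute value when $v>N$. For $v\le N$ this coefficient is $a_v$. Hence
\[
|Z(1)-e^{G(1)}|\le2\sum_{v>N}(110\eta)^v\le4(110\eta)^{N+1}.
\]
The number $G(1)$ is real, and $|G(1)|\le2n\eta\le8\eta(N+1)$. So
\[
|Z(1)e^{-G(1)}-1|\le4(120\eta)^{N+1}<\tfrac12 .
\]
Thus $Z(1)>0$ and $\log Z(1)=G(1)+O(\epsilon^3)=O(\epsilon n)$.
\end{proof}

The last line and~\eqref{E:coeff} give the more precise statement
\begin{equation}\label{E:second}
\log Z(1)=a_1+a_2-\tfrac12a_1^2+O(\epsilon^3n).
\end{equation}
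To evaluate it, put $C_p(\lambda)=\sum_{(i,j)\in\lambda}(j-i)^p$. By the
classical formulas of Frobenius, the class sums of types $(2)$, $(3)$ and
$(2,2)$ act in the representation $\lambda$ by the scalars
\[
C_1,\qquad C_2-\tbinom n2,\qquad\tfrac12\big(C_1^2-3C_2+n(n-1)\big),
\]
and these classes have sizes $\binom n2$, $2\binom n3$ and $3\binom n4$.
When $\kappa=(n)$, a class contributes to $Z(1)$ the product of its three
scalars divided by the square of its size. Suppose that each of
$\lambda,\mu,\nu$ satisfies
\begin{equation}\label{E:hyp}
h\le\sqrt n\,\log^2n,\qquad C_1=O(n^{1.3}),\qquad C_2=O(n^2).
\end{equation}
Then $\epsilon^3n\to0$ and the types $(2)$ and $(2,2)$ contribute $o(1)$,
so~\eqref{E:second} becomes
\begin{equation}\label{E:limit}
\log\frac{n!\,g(\lambda,\mu,\nu)}{f^\lambda f^\mu f^\nu}
=9\prod_{\xi=\lambda,\mu,\nu}\Big(\frac{C_2(\xi)}{n^2}-\frac12\Big)+o(1).
\end{equation}

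For random partitions we use three known results. Put $\gamma=\pi/\sqrt6$.
The first is the estimate of Hardy and Ramanujan, by which the number $p_n$
of partitions of $n$ has order $n^{-1}e^{2\gamma\sqrt n}$. The second is
due to Fristedt~\cite{F}. Let $J_1,J_2,\ldots$ be independent with
$\Pr(J_k\ge j)=e^{-\gamma jk/\sqrt n}$. Then the event $\sum kJ_k=n$ has
probability of order $n^{-3/4}$, and conditionally on it the $J_k$ are the
multiplicities of the parts of a uniformly random partition of $n$. The
third is the limit shape theorem~\cite{V}. It says that the uniform measure
on the boxes of a random partition, scaled by $n^{-1/2}$, converges weakly
in probability to area measure on
\[
\Omega=\{(x,y):x,y\ge0,\ e^{-\gamma x}+e^{-\gamma y}\ge1\}.
\]

\begin{proof}[Proof of Theorem~\ref{T:random}]
At most $p_{n-k}$ partitions of $n$ have largest part $k$. Applying this to
$\lambda$ and $\lambda'$ gives
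\[
\Pr(h_\lambda\ge2x)=O\big(n^2e^{-\gamma x/\sqrt n}\big).
\]
With $2x=c^{1/3}n^{2/3}$, the first assertion follows from
Theorem~\ref{T:main}. We also see that $h_\lambda\le\sqrt n\log^2n$ with
probability $\to1$.

Let $p\in\{2,4\}$ and $S_p=\sum k^pJ_k$. For fixed $j$, the $j$th cumulant
of $J_k$ is $O(\theta^k/(1-\theta^k)^j)$, where
$\theta=e^{-\gamma/\sqrt n}$. So the $j$th cumulant of $S_p$ is
$O(n^{(pj+1)/2})$, and the twentieth central moment of $S_p$ is
$O(n^{10p+5})$. Hence $S_p$ is within $n^{p/2+0.3}$ of its mean, except
with probability $O(1/n)$. After conditioning, we find that
$\sum\lambda_i^p$ is within $n^{p/2+0.3}$ of that mean with probability
$\to1$, and by symmetry so is $\sum(\lambda_j')^p$. Therefore, with
probability $\to1$,
\[
2C_1(\lambda)=\sum\lambda_i^2-\sum(\lambda_j')^2=O(n^{1.3}),\qquad
\sum_{(i,j)\in\lambda}|j-i|^3=O(n^{5/2}).
\]
The second bound supplies the uniform integrability needed to pass to the
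limit shape, so $C_2(\lambda)/n^2\to\iint_\Omega(x-y)^2$ in probability.
Expanding $-\log(1-e^{-\gamma x})$ as a series gives
\[
\iint_\Omega x^2=\frac{2\zeta(4)}{\gamma^4}=\frac45,\qquad
\iint_\Omega xy=\frac1{2\gamma^4}\sum_{a,b\ge1}\frac1{ab(a+b)^2}
=\frac{\zeta(4)}{4\gamma^4}=\frac1{10}.
\]
The limit is thus $7/5$. So~\eqref{E:hyp} holds with probability $\to1$,
and the right side of~\eqref{E:limit} tends in probability to
$9(9/10)^3=6561/1000$.
\end{proof}

\begin{proof}[Proof of Corollary]
We have $n!/h_\lambda^n\le f^\lambda\le\sqrt{n!}$, the first inequality by
the hook length formula. So each of the three degrees is
$\sqrt{n!}\,e^{O(n)}$, and Theorem~\ref{T:main} applies with
$\epsilon=O(n^{-1/2})$. Staircases and squares have $C_1=0$, and $C_2/n^2$
tends to $1/3$ for staircases and to $1/6$ for squares. Now
use~\eqref{E:limit}.
\end{proof}

\section{Remarks}\label{S:remarks}
\subsection{}
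Three factors are needed in Theorem~\ref{T:random}, since a product of two
different irreducible characters of $\Sn$ misses the trivial one.

The hypothesis of Theorem~\ref{T:main} is sharp apart from the value of
$c$. By Schur--Weyl duality, $g(\lambda,\mu,\nu)=0$ whenever
$\lambda_1'>\mu_1'\nu_1'$. Take $n=a(a^2+1)$, let $\mu=\nu$ be the
rectangle with $a$ rows of length $a^2+1$, and let $\lambda=\mu'$. Then
$g(\lambda,\mu,\nu)=0$, while $h_\lambda h_\mu h_\nu=(a^2+a)^3\sim n^2$ as
$a\to\infty$. So $c$ cannot exceed $1$. The value that our proof gives is
far smaller.

\begin{question}
For which $c$ does $h_\lambda h_\mu h_\nu\le cn^2$ imply
$g(\lambda,\mu,\nu)>0$ once $n$ is large?
\end{question}

No simple test should be expected for all triples, because deciding whether
a Kronecker coefficient is positive is NP-hard~\cite{IMW}.

\subsection{}
Miller~\cite{M} also asked for the proportion of zeros in the character
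table of $\Sn$. Miller and Scheinerman~\cite{MS} conjecture that it is
asymptotic to $2/\log n$, and Peluse and Soundararajan~\cite{PS} prove this
asymptotic for the zeros of certain special kinds. We do not settle that
question. It concerns the same numbers as Theorem~\ref{T:random}, because
the eigenvalues of the matrix $(g(\lambda,\mu,\nu))_{\mu,\nu}$ are the
entries in row $\lambda$ of the table. We have shown that, for most
$\lambda$, almost all entries of this matrix are nonzero. The proportion of
zeros in the table tends to zero exactly when the following has a positive
answer.

\begin{question}
For a uniformly random $\lambda$, does the rank of
$(g(\lambda,\mu,\nu))_{\mu,\nu}$, divided by $p_n$, tend to one in
probability?
\end{question}

\end{document}
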